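\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage,amssymb}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\StA}{\mathcal{A}}
\newcommand{\StB}{\mathcal{B}}
\newcommand{\StP}{\mathcal{P}}
\newcommand{\Smd}{\mathcal{S}}
\newcommand{\Joker}{\mathrm{Joker}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\id}{id}

\title[Realisability up to a finite smash factor]
{Realisability up to a finite smash factor and
$v_n$-self maps of periodicity one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
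Let $p$ be an odd prime. We prove that every finite module over the
mod~$p$ Steenrod algebra becomes realisable after tensoring with the
cohomology of a suitable non-contractible finite spectrum, and that two
finite $p$-local spectra with isomorphic cohomology become equivalent
after smashing with such a spectrum. The same method gives, for every
$n\geq1$, a finite spectrum of type~$n$ with a $v_n$-self map of
periodicity one. At the prime~$2$ we prove the existence statement for
all iterated doubles of a realisable module, in particular for those of
the Joker.
\end{abstract}

\maketitle

\section*{Introduction}

A finite module over the Steenrod algebra $\StA$ is \emph{realisable} if
it is the cohomology of a finite spectrum. Realisability is usually
decided one module at a time. For example, Baker~\cite{Baker} used Toda
brackets to realise the Joker and its first two iterated doubles, and
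secondary operations to rule out all the later ones; the unstable problem
was completed by Baker \& Bauer~\cite{BakerBauer}. There is a general
obstruction theory, going back to Toda~\cite{Toda}, but its obstruction
groups are seldom computable.

We show that at an odd prime the problem has a uniform answer once a
finite smash factor is allowed. By Theorem~\ref{thm:existence}, for
\emph{every} finite $\StA$-module~$M$ there are finite spectra $X$ and
$F\not\simeq*$ with
\[
H^*(X)\cong M\otimes H^*(F).
\]
By Theorem~\ref{thm:uniqueness}, realisations are unique in the same
sense: if $X$ and $Y$ are finite and $H^*(X)\cong H^*(Y)$, then
$X\wedge F\simeq Y\wedge F$ for some finite $F\not\simeq*$. The content
of these statements is the finiteness of~$F$. A finite factor never
trivialises the action of the reduced powers, see
Remark~\ref{rem:sharp}.

The best known realisation problem concerns the Smith--Toda complexes
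$V(n)$ and the self maps used to build them. Hopkins \& Smith~\cite{HS}
proved that a finite spectrum of type~$n$ has a self map inducing some
power $v_n^k$ in Morava $K$-theory, and $k$ is called its
\emph{periodicity}. Bhattacharya \& Egger~\cite{BE} ask which type~$n$
spectrum, at a given prime, has the smallest periodicity. Periodicity one
is known to occur for $p=2$ and $n\leq2$~\cite{DM,BE}, for $p=3,5$ and
$n\leq2$~\cite{BP,Toda}, and for $p\geq7$ and $n\leq3$~\cite{Toda}. Recent
preprints construct $V(4)$ for $p\geq11$~\cite{Angeltveit}, and each
$V(n)$ at some prime depending on~$n$~\cite{OpenAI}. At a fixed prime this
route ends, since Nave~\cite{Nave} showed that $V((p+1)/2)$ does not exist
for $p\geq7$. As far as we know, there was no prime at which periodicity
one had been obtained for infinitely many~$n$.

Theorem~\ref{thm:selfmap} gives periodicity one for every odd prime and
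every $n\geq1$. It provides a finite spectrum $X_n$ of type~$n$, whose
$BP$-homology is free over $BP_*/(p,v_1,\ldots,v_{n-1})$, and a map
\[
\Sigma^{2p^n-2}X_n\longrightarrow X_n
\]
inducing multiplication by~$v_n$. The proof uses neither the nilpotence
theorem nor vanishing lines, so it also gives a short proof at odd primes
of Mitchell's theorem~\cite{Mitchell} that type~$n$ spectra exist.

These results all come from Theorem~\ref{thm:kill}: a map to $S^0$ from
a finite complex with even cells, if it is zero in mod~$p$ homology,
becomes null after smashing with an explicit summand of a smash power of
its own mapping cone. The use of symmetric group idempotents on smash
powers is due to Jeff Smith, see~\cite{HS,KL} and
\cite[appendix~C]{Orange}. The new step is to compare two such summands
whose partitions differ by one box.

This step fails at the prime~$2$, and we do not know whether the three
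main results hold there. For $p=2$ we prove in Theorem~\ref{thm:doubles}
that all iterated doubles of a realisable module are realisable up to a
finite factor. This applies to the higher Jokers excluded
in~\cite{Baker}.

The representation theory needed for Theorem~\ref{thm:kill} is proved in
an appendix.

\tableofcontents

\section*{Conventions \& notations}

Unless we say otherwise, $p$ is an odd prime and $q=2p-2$. All spectra
are $p$-local and maps are taken up to homotopy. We write $H=H\F_p$, and
$DX$ for the Spanier--Whitehead dual of~$X$. A finite spectrum is
\emph{even} if it has cells in even dimensions only.

Homomorphisms of graded modules preserve degree, and $(M[k])^i=M^{i-k}$.
Tensor products of $\StA$-modules carry the diagonal action. The
augmentation ideal of a connected algebra $\StB$ is~$\StB^+$.

We use Araki's generators for $BP_*=\Z_{(p)}[v_1,v_2,\ldots]$, with
$v_0=p$ and $I_n=(v_0,\ldots,v_{n-1})$. By~\cite{BM}, $BP$ is an $E_4$ ring
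spectrum, so the homotopy category of $BP$-modules is symmetric monoidal.

\section{Some recollections on idempotents and smash powers}
\label{sec:idempotents}

For a partition $\kappa$ of~$k$, let $\chi_\kappa$ be the corresponding
irreducible character of $\Sigma_k$, and let $h(\kappa)$ be the product of
the hook lengths of~$\kappa$. By the hook length formula, the associated
central idempotent of $\Q\Sigma_k$ is
\[
z_\kappa=\frac1{h(\kappa)}\sum_{\sigma\in\Sigma_k}\chi_\kappa(\sigma)\,\sigma .
\]
The character is integer valued, so $z_\kappa\in\Z_{(p)}\Sigma_k$ when
$p\nmid h(\kappa)$. In that case, for any finite spectrum~$C$, it splits
off a finite wedge summand $z_\kappa C^{\wedge k}$ with homology
$z_\kappa\bigl(H_*(C)^{\otimes k}\bigr)$. Here permutations act with the
usual signs. The same formula holds in $K(n)$-homology, as $K(n)$ is
homotopy commutative for odd~$p$.

Fix $m\geq1$. We will use the two partitions
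\begin{align*}
\lambda&=\bigl(m+1,\;m^{p-1},(m-1)^{p-1},\ldots,1^{p-1}\bigr),\\
\lambda^+&=\bigl(m+2,\;m^{p-1},(m-1)^{p-1},\ldots,1^{p-1}\bigr),
\end{align*}
where exponents denote repeated parts. They are partitions of
$r=m+1+(p-1)\binom{m+1}2$ and of $r+1$.

\begin{lem}\label{lem:hooks}
The numbers $h(\lambda)$ and $h(\lambda^+)$ are prime to~$p$.
\end{lem}
\begin{proof}
Among the rows of length $l\leq m$ take the $t$-th from the bottom, where
$1\leq t\leq p-1$. Its box in column~$j$ has hook length $p(l-j)+t$.
Suppose that the first row has length $m+\varepsilon$ with
$\varepsilon\in\{1,2\}$. Its box in column $j\leq m$ has hook length
$p(m+1-j)+\varepsilon$, and its remaining boxes have hook lengths $1$
or~$2$.
\end{proof}

Let $U$ be a graded $\F_p$-vector space with a basis consisting of one
element $u$ of even degree and elements $w_1,\ldots,w_m$ of odd degree.
The \emph{weight} of a tensor product of basis elements is the number of
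factors equal to~$u$. Let $\partial_j$ be the odd derivation of the tensor
algebra given by
\[
\partial_ju=0,\qquad \partial_jw_i=\delta_{ij}u.
\]
The $\partial_j$ raise weight by one, commute with permutations, and
define an action of an exterior algebra
$\Lambda(\partial_1,\ldots,\partial_m)$. Put
\[
R=z_\lambda\,U^{\otimes r},\qquad
R^+=z_{\lambda^+}(R\otimes U)\subseteq U^{\otimes(r+1)}.
\]
Since $z_{\lambda^+}$ is central, $R^+$ is a summand of $R\otimes U$. The
next result is proved in Appendix~\ref{app:tensor}.

\begin{prop}\label{prop:algebra}
With this notation:
\begin{enumerate}
\item[(a)] $R$ is non-zero, and it is the free
$\Lambda(\partial_1,\ldots,\partial_m)$-module on its weight one part;
\item[(b)] the map $\theta\colon R\to R^+$ given by
$\theta(x)=z_{\lambda^+}(x\otimes u)$ is an isomorphism.
\end{enumerate}
\end{prop}

\section{Annihilating maps from even complexes}\label{sec:kill}

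Let $W$ be an even finite spectrum with $m\geq1$ cells, and let
$g\colon W\to S^0$ be zero in mod~$p$ homology. Form the cofibre sequence
\[
W\xrightarrow{\;g\;}S^0\xrightarrow{\;i\;}C .
\]
Then $H_*(C)$ has a basis consisting of $u=i_*(1)$ and $m$ classes of odd
degree, so we can take $U=H_*(C)$ in Section~\ref{sec:idempotents}. Define
\[
F(g)=z_\lambda C^{\wedge r}.
\]

\begin{thm}\label{thm:kill}
The finite spectrum $F(g)$ is not contractible, and there is a map
$\mu\colon F(g)\wedge C\to F(g)$ with $\mu\circ(1\wedge i)=\id$.
Consequently $1_{F(g)}\wedge g$ is null.
\end{thm}
\begin{proof}
We have $H_*(F(g))=R\neq0$. The idempotent $z_{\lambda^+}z_\lambda$ of
$\Z_{(p)}\Sigma_{r+1}$ splits off a summand $F^+$ of $F(g)\wedge C$ with
homology~$R^+$. Let $\pi$ be the projection onto it. The composite
\[
F(g)\xrightarrow{\;1\wedge i\;}F(g)\wedge C\xrightarrow{\;\pi\;}F^+
\]
induces $\theta$ in homology, so it is an equivalence by
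Proposition~\ref{prop:algebra}(b). Take $\mu$ to be $\pi$ followed by the
inverse equivalence. Then
$1\wedge g=\mu\circ(1\wedge i)\circ(1\wedge g)=0$.
\end{proof}

\begin{rem}\label{rem:sharp}
There are limits to what a finite factor can do. Let $M$ and $L\neq0$ be
finite $\StA$-modules, and let $M_0$ be $M$ with the trivial action. If a
reduced power of positive degree acts non-trivially on~$M$, then
$M\otimes L\not\cong M_0\otimes L$.

Indeed, an isomorphism would give
$M^{\otimes k}\otimes L\cong M_0^{\otimes k}\otimes L$ for all~$k$. On the
right, operations of large degree vanish, with a bound independent of~$k$.
Now choose $x\in M$ for which the largest $j$ with $\mathrm{P}^jx\neq0$ is
positive, and choose $y\neq0$ of top degree in~$L$. Then
\[
\mathrm{P}^{kj}(x^{\otimes k}\otimes y)=(\mathrm{P}^jx)^{\otimes k}\otimes y\neq0
\]
for every~$k$, a contradiction.

In particular, no non-contractible finite spectrum annihilates
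$\alpha_1\colon S^{2p-3}\to S^0$, so evenness cannot be dropped from
Theorem~\ref{thm:kill}. The same argument with Steenrod squares shows that
the theorem is false for $p=2$ and $g=2\colon S^0\to S^0$.
\end{rem}

\section{Constructing $v_n$-self maps of periodicity one}
\label{sec:selfmaps}

Fix $n\geq1$ and put $d=2p^n-2$. Let $T$ be the $d$-skeleton of $BP$ in a
minimal cell structure. The class $v_n$ lifts to a map $S^d\to T$, whose
dual is a map $\gamma\colon\Sigma^dDT\to S^0$. The spectrum
\[
W=\Sigma^dD(T/S^0)
\]
is even, with cells in dimensions between $0$ and $d-q$. Let $g$ be the
restriction of $\gamma$ to~$W$, and choose a map $v$ completing the
following map of cofibre sequences.
\[
\xymatrix{
W\ar[r]\ar@{=}[d] & \Sigma^dDT\ar[r]\ar[d]^{\gamma} & S^d\ar@{-->}[d]^{v}\\
W\ar[r]^{g} & S^0\ar[r]^{i} & C
}
\]
In any multiplicative homology theory we write $u=i_*(1)$.

\begin{lem}\label{lem:cone}
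The image of $g_*\colon BP_*(W)\to BP_*$ is~$I_n$, and the Hurewicz image
of $v$ in $BP_d(C)$ is $v_nu$.
\end{lem}
\begin{proof}
The submodule $BP_*(T)\subseteq BP_*BP=BP_*[t_1,t_2,\ldots]$ is free on the
monomials $t^\alpha$ of degree at most~$d$, and the Hurewicz image of
$S^d\to T$ is
\[
\eta_R(v_n)=v_n+\sum_{\alpha\neq0}c_\alpha t^\alpha .
\]
Up to a shift, $BP_*(\Sigma^dDT)$ is the dual of $BP_*(T)$, and $\gamma_*$
is evaluation on $\eta_R(v_n)$. The submodule $BP_*(W)$ consists of the
functionals which vanish on~$1$. So the image of $g_*$ is the ideal $J$
generated by the~$c_\alpha$.

We recall from~\cite[section~4.3 and appendix~A2]{Green} that $v_n$ is
invariant modulo~$I_n$, and that
\[
\eta_R(v_n)\equiv\sum_{0\leq j\leq n}v_jt_{n-j}^{p^j}
\pmod{(v_0,v_1,\ldots)^2}.
\]
The first fact gives $J\subseteq I_n$. By the second, for $j<n$ the
coefficient of $t_{n-j}^{p^j}$ is a unit multiple of $v_j$ modulo~$I_j$.
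Hence $J=I_n$.

The functional dual to the basis element $1$ maps to the generator of
$BP_d(S^d)$, and $\gamma_*$ sends it to~$v_n$. This proves the second
statement.
\end{proof}

We also need the $BP$-modules
\[
P(n)=BP/v_0\wedge_{BP}\cdots\wedge_{BP}BP/v_{n-1},
\qquad \pi_*(P(n))=BP_*/I_n,
\]
whose homotopy colimit over $n$ is~$H$. Multiplication by $v_j$ on
$BP/v_j$ is null as a map of $BP$-modules, because the obstruction lies in
an odd homotopy group of $BP/v_j$. Therefore multiplication by any element
of $I_n$ is null on~$P(n)$.

\begin{thm}\label{thm:selfmap}
For every odd prime $p$ and every $n\geq1$ there is a finite spectrum
$X_n$ of type~$n$ and a map $f\colon\Sigma^{2p^n-2}X_n\to X_n$ with the
following properties.
\begin{enumerate}
\item[(a)] The map $f$ induces multiplication by $v_n$ on $BP_*(X_n)$ and
on $K(n)_*(X_n)$, and it induces zero on $K(j)_*(X_n)$ for $j\neq n$.
\item[(b)] The identity map of $X_n$ has order~$p$.
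\item[(c)] The map $BP\wedge X_n\to P(n)\wedge X_n$ is a split
monomorphism of $BP$-modules, and $BP_*(X_n)$ is a free
$BP_*/I_n$-module.
\end{enumerate}
\end{thm}
\begin{proof}
As $W$ is even, $E_*(W)=E_*\otimes_{BP_*}BP_*(W)$ for $E=H$ and $E=K(n)$.
By Lemma~\ref{lem:cone}, $g$ is zero in both theories. So
Theorem~\ref{thm:kill} applies, and we put $X_n=F(g)$ and
\[
f\colon X_n\wedge S^d\xrightarrow{\;1\wedge v\;}X_n\wedge C
\xrightarrow{\;\mu\;}X_n .
\]

Let $E$ be $BP$ or a Morava $K$-theory. For $x\in E_*(X_n)$ we have
$\mu_*(x\times u)=x$, so
\[
f_*(x)=\mu_*(x\times v_nu)=v_nx .
\]
This proves~(a), since $v_n$ maps to zero in $K(j)_*$ for $j\neq n$.

If $j<n$ then $v_ju=0$ in $BP_*(C)$. Hence $u=0$ in $K(j)_*(C)$, and the
identity $x=\mu_*(x\times u)$ shows that $K(j)_*(X_n)=0$. On the other
hand, $K(n)_*(C)$ has a basis consisting of $u$ and $m$ odd classes, where
$m$ is the number of cells of~$W$. So
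$K(n)_*(X_n)\cong K(n)_*\otimes R\neq0$, and $X_n$ has type~$n$.

The spectrum $C$ is connective, so $\pi_0(C)=BP_0(C)=\Z/p$. Thus $pi=0$ and
$p\cdot\id=\mu\circ(1\wedge pi)=0$, which gives~(b).

For $j<n$, the $BP$-module map $\Sigma^{|v_j|}BP\to BP\wedge C$
classifying $v_ju$ is null. Smashing it with $X_n$ and composing
with~$\mu$, we see that multiplication by $v_j$ is null on the $BP$-module
$BP\wedge X_n$. The map in~(c) is therefore a composite of $n$ inclusions
into cofibres of null maps, so it splits. Finally, $BP\wedge W$ is a wedge
of suspensions of $BP$, and the components of $BP\wedge g$ lie in~$I_n$.
Hence $P(n)\wedge g$ is null, and $P(n)\wedge C^{\wedge r}$ is a finite
wedge of suspensions of~$P(n)$. So $BP_*(X_n)$ is a summand of a finitely
generated free module over the connected algebra $BP_*/I_n$, and is itself
free.
\end{proof}

\section{Realising homomorphisms and summands}\label{sec:maps}

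We now apply Theorem~\ref{thm:kill} a second time. The outcome is that
Adams filtration two can replace the evenness hypothesis.

\begin{prop}\label{prop:filtration2}
Let $K_0\xrightarrow{a_1}K_1\xrightarrow{a_2}K_2$ be maps of finite
spectra which are both zero in mod~$p$ homology. There is a finite
spectrum $F\not\simeq*$ with $p\cdot\id_F=0$ such that $a_2a_1\wedge1_F$
is null.
\end{prop}
\begin{proof}
The composites $K_{j-1}\to K_j\to H\wedge K_j$ are null. Since the sources
are finite, the composites $K_{j-1}\to K_j\to P(n)\wedge K_j$ are null for
large~$n$. By Theorem~\ref{thm:selfmap}(c), so are the composites
\[
K_{j-1}\wedge X_n\longrightarrow K_j\wedge X_n
\longrightarrow BP\wedge K_j\wedge X_n .
\]
Let $\overline{BP}$ be the fibre of the unit $S^0\to BP$. Each
$a_j\wedge1$ lifts to $\overline{BP}\wedge K_j\wedge X_n$, so
$a_2a_1\wedge1$ lifts to
$\overline{BP}\wedge\overline{BP}\wedge K_2\wedge X_n$. The spectrum
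$\overline{BP}\wedge\overline{BP}$ has finite type, with cells in positive
even dimensions. Hence $a_2a_1\wedge1_{X_n}$ factors through
$g\wedge1_{K_2\wedge X_n}$, where $g\colon W\to S^0$ is defined on a
non-trivial finite skeleton of $\overline{BP}\wedge\overline{BP}$ and is
zero in homology. Take $F=X_n\wedge F(g)$.
\end{proof}

Call a linear map $M\otimes H^*(F)\to M'\otimes H^*(F)$ \emph{strictly
triangular} if it sends $M\otimes H^k(F)$ into $M'\otimes H^{<k}(F)$ for
all~$k$. When $F$ is finite, a strictly triangular endomorphism is
nilpotent.

\begin{prop}\label{prop:maps}
Let $X$ and $Y$ be finite spectra and let $\varphi\colon H^*(Y)\to H^*(X)$
be $\StA$-linear. There is a finite spectrum $F\not\simeq*$ with
$p\cdot\id_F=0$, and a map $f\colon X\wedge F\to Y\wedge F$, such that
$f^*-\varphi\otimes1$ is strictly triangular.
\end{prop}
\begin{proof}
Let $\overline H$ be the fibre of $S^0\to H$, and let $E$ be the cofibre
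of $\overline H\wedge\overline H\to S^0$. There is a cofibre sequence
\[
E\longrightarrow H\longrightarrow\Sigma\overline H\wedge H
\]
whose second map induces $d_1$ in the canonical Adams resolution. The dual
$\varphi_*\colon H_*(X)\to H_*(Y)$ of $\varphi$ corresponds to a primitive
element of $H_0(DX\wedge Y)=[X,Y\wedge H]$, that is, to a $d_1$-cycle. It
therefore lifts to $Y\wedge E$.

Since $X$ is finite and $\overline H\wedge\overline H$ is connective, this
lift factors through a map $\psi\colon X\to Y\wedge C$, where $C$ is the
cofibre of $K_0\to\overline H\wedge\overline H\to S^0$ for some connective
finite spectrum~$K_0$. The homology of $C$ is spanned by the class $u$ of
$S^0$ and classes of positive degree, and by construction
\[
\psi_*(x)\equiv\varphi_*(x)\otimes u\pmod{H_*(Y)\otimes H_{>0}(C)}.
\]

The maps $K_0\to\overline H$ and $\overline H\to S^0$ are zero in
homology. The first factors through a finite skeleton $K_1$ of
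$\overline H$, which we take so large that $K_0\to K_1$ is zero in
homology. Proposition~\ref{prop:filtration2} gives a spectrum $F$ which
annihilates $K_0\to S^0$, so the inclusion $F\to C\wedge F$ has a
retraction~$\rho$. Put $f=(1\wedge\rho)\circ(\psi\wedge1)$. For
$y\in H_k(F)$ we have
\[
f_*(x\otimes y)\equiv\varphi_*(x)\otimes y\pmod{H_*(Y)\otimes H_{>k}(F)},
\]
and dualising gives the result.
\end{proof}

If $\varphi$ is an isomorphism then so is~$f^*$, and $f$ is an
equivalence. This proves our uniqueness theorem.

\begin{thm}\label{thm:uniqueness}
Let $p$ be odd. If $X$ and $Y$ are finite spectra whose cohomologies are
isomorphic as $\StA$-modules, then $X\wedge F\simeq Y\wedge F$ for some
finite spectrum $F\not\simeq*$.
\end{thm}

The triangular error term is also harmless for idempotents.

\begin{cor}\label{cor:summands}
If $M$ is a direct summand of a realisable $\StA$-module, then
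$M\otimes H^*(F)$ is realisable for some finite spectrum $F\not\simeq*$.
\end{cor}
\begin{proof}
Let $M$ be the image of an idempotent endomorphism $\varphi$ of $H^*(X)$,
and choose $F$ and $f$ as in Proposition~\ref{prop:maps}. The ring
$[X\wedge F,X\wedge F]$ is finite, so some power $f^k$ with $k\geq1$ is
idempotent. It splits off a finite spectrum whose cohomology is the image
of $e'=(f^k)^*$.

Put $e=\varphi\otimes1$. Then $e'-e$ is strictly triangular, so the
$\StA$-linear map
\[
s=e'e+(1-e')(1-e)
\]
differs from the identity by a strictly triangular map. Thus $s$ is an
automorphism with $se=e's$, and the image of $e'$ is isomorphic to the
image $M\otimes H^*(F)$ of~$e$.
\end{proof}

\section{Realising finite $\StA$-modules}\label{sec:modules}

Let $\Smd$ be the class of direct summands of realisable modules. It is
closed under finite sums, summands and tensor products. In view of
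Corollary~\ref{cor:summands}, our task is to bring a given module into
$\Smd$ by tensoring.

Let $\StP\subseteq\StA$ be the subHopf algebra of reduced powers. For
$n\geq1$, let $\StB_n$ be the subHopf algebra dual to
$\StA_*/(\tau_0,\ldots,\tau_{n-1})$. It is generated by $\StP$ and the
Milnor primitives $Q_j$ with $j\geq n$, where $|Q_j|=2p^j-1$. The Milnor
basis shows that $\StB_n$ agrees with $\StP$ in degrees below $2p^n-1$,
that $\StB_n^+$ vanishes in degrees below~$q$, and that
\[
\StA=\Lambda(Q_0,\ldots,Q_{n-1})\otimes\StB_n
\]
as a right $\StB_n$-module.

Call an $\StA$-module \emph{$n$-induced} if it has the form
$\StA\otimes_{\StB_n}L'$. For every $\StA$-module $M$ there is the standard
natural isomorphism
\begin{equation}\label{eq:tensor}
M\otimes(\StA\otimes_{\StB_n}L')\cong\StA\otimes_{\StB_n}(M\otimes L').
\end{equation}
So if $L$ is $n$-induced then so is $M\otimes L$, and this module depends
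only on the restriction of $M$ to~$\StB_n$.

The extension in the next proof represents Toda's first obstruction. Its
connection with direct summands of realisable modules is due to Benson,
Krause \& Schwede~\cite{BKS}.

\begin{lem}\label{lem:first}
Let $L\in\Smd$ be $n$-induced. Let $M$ be a finite $\StA$-module such that
every degree preserving linear map
\begin{equation}\label{eq:cochains}
(\StB_n^+)^{\otimes3}\otimes M[-1]\longrightarrow M
\end{equation}
is zero. Then $M\otimes L\in\Smd$.
\end{lem}
\begin{proof}
Choose an exact sequence $0\to\Omega\to G_1\to G_0\to M\to0$ in which
$G_0$ and $G_1$ are free $\StA$-modules, bounded below and of finite type.
Realise $G_1\to G_0$ by a map of generalised Eilenberg--Mac~Lane spectra,
and let $Z$ be its fibre. We obtain an exact sequence
\[
0\to M\longrightarrow H^*(Z)\longrightarrow\Omega[-1]\to0 .
\]
As $G_0$ and $G_1$ are free over $\StB_n$, its class as an extension of
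$\StB_n$-modules lies in
\[
\Ext^1_{\StB_n}(\Omega[-1],M)\cong\Ext^3_{\StB_n}(M[-1],M).
\]
This group is zero, since the maps~\eqref{eq:cochains} are the
$3$-cochains of the normalised bar complex. So there is a $\StB_n$-linear
retraction $H^*(Z)\to M$.

Let $Z'$ be a finite skeleton of $Z$ having the same cohomology up to the
top degree of~$M$. Then $M\to H^*(Z')$ also has a $\StB_n$-linear
retraction. By~\eqref{eq:tensor}, $M\otimes L$ is an $\StA$-module summand
of $H^*(Z')\otimes L$, which belongs to~$\Smd$.
\end{proof}

The simplest $n$-induced module is $\Lambda(Q_0,\ldots,Q_{n-1})$, which
would be the cohomology of $V(n-1)$. The following substitute exists for
all~$n$.

\begin{lem}\label{lem:induced}
For every $n\geq1$, the class $\Smd$ contains a non-zero $n$-induced
module~$L_n$.
\end{lem}
\begin{proof}
We start with the cohomology of the Moore spectrum,
$L_1=\StA\otimes_{\StB_1}\F_p$. Suppose that $L_n$ has been constructed.

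In the cohomology of the $2p^n$-skeleton of $B\Z/p$, the generator $y$ of
degree one and the classes $(\beta y)^{p^j}$ with $0\leq j\leq n$ span an
$\StA$-submodule. A suitable shift of its dual is an $\StA$-module $U$ with
basis $u,w_0,\ldots,w_n$, where
\[
|u|=0,\qquad |w_j|=1-2p^j,\qquad Q_iw_j=\delta_{ij}u\quad(i\geq0).
\]

We check that $U$ satisfies the hypothesis of Lemma~\ref{lem:first}. The
degrees of $U[-1]$ are $-1$ and the numbers $-2p^j$, while $U$ vanishes in
positive degrees. So a map~\eqref{eq:cochains} can be non-zero on
$b_1\otimes b_2\otimes b_3\otimes x$ only if $|x|=-2p^j$ for some $j$ and
$|b_1|+|b_2|+|b_3|\leq2p^n$. Each $b_i$ then has degree at most $2p^n-2q$,
so it lies in $\StP$ and its degree is divisible by~$q$. The total degree
is therefore congruent to $-2$ modulo~$q$. But the degrees of $U$ are
congruent to $0$ or $-1$, and $q\geq4$. Hence $U\otimes L_n\in\Smd$.

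Now apply Section~\ref{sec:idempotents} to $U$, with $m=n+1$. Since $\StA$
is cocommutative, $R=z_\lambda U^{\otimes r}$ is an $\StA$-module summand
of $U^{\otimes r}$. On it $Q_0,\ldots,Q_n$ act as the derivations
$\partial_j$, the higher $Q_i$ act as zero, and $\StP$ preserves weight.
So the weight one part $R_1$ is a $\StB_{n+1}$-submodule, and by
Proposition~\ref{prop:algebra}(a) the natural map
\[
\StA\otimes_{\StB_{n+1}}R_1=\Lambda(Q_0,\ldots,Q_n)\otimes R_1
\longrightarrow R
\]
is an isomorphism of non-zero modules. Thus
$L_{n+1}=R\otimes L_n^{\otimes r}$ is non-zero and $(n+1)$-induced. It lies
in $\Smd$ because it is a summand of $(U\otimes L_n)^{\otimes r}$.
\end{proof}

\begin{thm}\label{thm:existence}
Let $p$ be odd. For every finite $\StA$-module $M$ there are finite
spectra $X$ and $F\not\simeq*$ such that
$H^*(X)\cong M\otimes H^*(F)$ as $\StA$-modules.
\end{thm}
\begin{proof}
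Choose $n\geq1$ such that $2p^n-2$ exceeds the difference between the top
and bottom degrees of~$M$. Let $M'$ be the underlying $\StP$-module
of~$M$, made into an $\StA$-module through the quotient map
$\StA\to\StA/(\beta)\cong\StP$. The $Q_j$ with $j\geq n$ act trivially
on~$M$, so $M$ and $M'$ agree as $\StB_n$-modules. By~\eqref{eq:tensor},
$M\otimes L_n\cong M'\otimes L_n$.

The module $M'$ is a direct sum of $\StA$-modules each concentrated in a
single residue class of degrees modulo~$q$. For such a summand, a
map~\eqref{eq:cochains} can involve only elements of $\StB_n$ of degree
less than $2p^n-1$. These degrees are divisible by~$q$, so the map is
zero. By Lemma~\ref{lem:first}, $M\otimes L_n\in\Smd$.

By Corollary~\ref{cor:summands} applied to $L_n$, there are
non-contractible finite spectra $F_1$ and $F_2$ with
$L_n\otimes H^*(F_1)\cong H^*(F_2)$. Then $M\otimes H^*(F_2)\in\Smd$. A
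second application gives a finite $F_3\not\simeq*$ for which
$M\otimes H^*(F_2\wedge F_3)$ is realisable.
\end{proof}

Theorems~\ref{thm:uniqueness} and~\ref{thm:existence} can be combined as
follows. Homotopy types of non-contractible finite spectra form a
commutative monoid under the smash product, and isomorphism classes of
non-zero finite $\StA$-modules form one under the tensor product.

\begin{cor}\label{cor:completion}
For odd~$p$, cohomology induces an isomorphism between the group
completions of these two monoids.
\end{cor}
\begin{proof}
Surjectivity is Theorem~\ref{thm:existence}. Suppose that
$H^*(X)\otimes M\cong H^*(Y)\otimes M$ with $M\neq0$. By the same theorem
we may assume that $M=H^*(Z)$. Theorem~\ref{thm:uniqueness} then gives
$X\wedge Z\wedge F\simeq Y\wedge Z\wedge F$, which proves injectivity.
\end{proof}

\section{Iterated doubles at the prime $2$}\label{sec:doubles}

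In this section $p=2$. As in~\cite{Baker}, $\Delta^{(k)}M$ denotes the
$k$-fold double of~$M$. It is obtained by multiplying degrees by $2^k$ and
raising the coefficients of the $\StA_*$-coaction to the power~$2^k$. For
these modules Smith's construction suffices, given some known facts about
general linear groups.

Let $V$ be an $\F_2$-vector space of dimension $m\geq1$. We write
$L(\kappa)$, $\nabla(\kappa)$ and $T(\kappa)$ for the simple, induced and
indecomposable tilting modules of highest weight $\kappa$ for the
algebraic group $\GL(V)$. Let $V^{(k)}$ be the $k$-th Frobenius twist
of~$V$, and put
\[
\sigma=(2^k-1)(m-1,\ldots,1,0),\qquad
\sigma'=\sigma+(2^k,0,\ldots,0),\qquad \St_k=L(\sigma).
\]
We use the following results.
\begin{enumerate}
\item[(i)] We have $\St_k\cong\nabla(\sigma)$ and
$L(\sigma')\cong\St_k\otimes V^{(k)}\cong\nabla(\sigma')$
\cite[II.3.17--II.3.19]{Jantzen}. A simple induced module is tilting, so
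these modules are $T(\sigma)$ and $T(\sigma')$.
\item[(ii)] If $\kappa$ is a partition of $r$ into at most $m$ distinct
parts, then $T(\kappa)$ is a summand of $V^{\otimes r}$
\cite[section~4]{Erdmann}.
\item[(iii)] Every $\GL(V)$-endomorphism of $V^{\otimes r}$ is induced by
an element of $\F_2\Sigma_r$ \cite{DCP}.
\end{enumerate}

\begin{thm}\label{thm:doubles}
Let $Y$ be a finite $2$-local spectrum and let $k\geq1$. There is a finite
spectrum $F\not\simeq*$ such that $\Delta^{(k)}H^*(Y)\otimes H^*(F)$ is
realisable.
\end{thm}
\begin{proof}
We may assume that $V=H^*(Y)$ is non-zero. Its grading and its
$\StA$-action are given by homomorphisms of group schemes from
$\mathbb{G}_m$ and $\operatorname{Spec}\StA_*$ to $\GL(V)$. Restriction
along these is a tensor functor from $\GL(V)$-modules to graded
$\StA$-modules, and it sends $V^{(k)}$ to $\Delta^{(k)}V$.

Let $\kappa$ be $\sigma$ or $\sigma'$, and let $r$ be the sum of its
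parts. By (ii) and~(iii), some $y\in\Z\Sigma_r$ acts on $V^{\otimes r}$ as
a projection onto $T(\kappa)$. Let $S/2$ be the Moore spectrum. The
endomorphism ring of $Y^{\wedge r}\wedge S/2$ is finite, so a power of
$y\wedge1$ is idempotent. It splits off a finite spectrum $Y_\kappa$ with
cohomology $T(\kappa)\otimes H^*(S/2)$. By~(i),
\[
H^*(Y_{\sigma'})\cong\Delta^{(k)}V\otimes H^*(Y_\sigma),
\]
so we can take $F=Y_\sigma$.
\end{proof}

Both $\StA$-module structures on the Joker are realisable
\cite[theorem~4.1]{Baker}. Hence for all $n$ the modules $\Joker(n)_0$ and
$\Joker(n)_1$ of~\cite{Baker} are realisable up to a finite factor,
although for $n\geq4$ they are not themselves realisable
\cite[theorem~4.6]{Baker}.

\section*{Concluding remarks}

The main question left open is whether $v_n$-self maps of periodicity one
exist for all $n$ when $p=2$, and whether Theorems~\ref{thm:uniqueness}
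and~\ref{thm:existence} hold there. The partition $\lambda^+$ has a hook of
length two, and Remark~\ref{rem:sharp} shows that no other choice of
partitions can rescue Theorem~\ref{thm:kill}. However, that remark only
concerns maps of Adams filtration one. It remains possible that every map
of finite $2$-local spectra of Adams filtration at least two is
annihilated by some non-contractible finite spectrum.

Our complexes are explicit but large. For $p=3$ and $n=2$ the spectrum
$X_2$ is a summand of the $36$-th smash power of a complex with six cells,
whereas the example of~\cite{BP} has twelve cells. It would be interesting
to know how few cells are needed for periodicity one at a fixed prime as
$n$ grows.

\appendix
\section{Some summands of tensor powers}\label{app:tensor}

Here we prove Proposition~\ref{prop:algebra}. In characteristic zero the
modules involved are sums of typical representations, in Kac's sense, of
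the Lie superalgebra $\mathfrak{gl}(1|m)$; see Berele \& Regev~\cite{BR}.
We give a direct argument in characteristic~$p$, whose third step follows
the freeness criterion of Adams \& Margolis~\cite{AM}. A subscript denotes
weight.

\subsection*{The range of weights}
Let $\widetilde U$ be the free graded $\Z_{(p)}$-module on
$u,w_1,\ldots,w_m$. In $\Q\otimes\widetilde U^{\otimes k}$, the tensors
with $a$ factors $u$ and $b_j$ factors $w_j$ span the representation of
$\Sigma_k$ induced from the representation
$1\otimes\mathrm{sgn}\otimes\cdots\otimes\mathrm{sgn}$ of
$\Sigma_a\times\Sigma_{b_1}\times\cdots\times\Sigma_{b_m}$. By Pieri's
rule~\cite[I.5 and I.7]{Macdonald}, its constituents correspond to the
diagrams obtained from a row of length $a$ by successively adding vertical
strips of sizes $b_1,\ldots,b_m$. Each strip lengthens the first row by at
most one, so
\begin{equation}\label{eq:weights}
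z_\kappa\text{ vanishes in weight }a\text{ unless }
\kappa_1-m\leq a\leq\kappa_1 .
\end{equation}
Since $\widetilde U^{\otimes k}$ is torsion free, this also holds modulo
$p$ for $\kappa=\lambda,\lambda^+$. Thus the weights of $R$ lie in
$[1,m+1]$ and those of $R^+$ lie in $[2,m+2]$.

The diagram of $\lambda$ is obtained from its first row by adding the rest
of columns $1,\ldots,m$ in turn. So $z_\lambda\widetilde U^{\otimes r}$ is
a non-zero summand of a free module, and its reduction $R$ is non-zero.

\subsection*{Exactness of the derivations}
Let $U'\subseteq U$ be spanned by the $w_i$ with $i\neq j$. For the
differential $\partial_j$ the inclusion $U'\to U$ is a quasi-isomorphism.
Hence $(U')^{\otimes k}\to U^{\otimes k}$ is a $\Sigma_k$-equivariant
quasi-isomorphism. Its source has weight zero, where $z_\lambda$ and
$z_{\lambda^+}$ vanish by~\eqref{eq:weights}. Therefore every $\partial_j$
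is exact on $R$ and on~$R^+$.

\subsection*{Freeness}
Let $N$ be $R$ or $R^+$, with weights in $[c,c+m]$ where $c=1$ or $c=2$
respectively. Grade $N$ by $\Z^m$ according to the number of occurrences of
each~$w_j$. Put $N(0)=N$ and $N(j)=\partial_jN(j-1)$.

We claim that $\partial_l$ is exact on $N(j)$ whenever $l>j$. This holds
for $j=0$. If it holds for $j-1$, then
\begin{equation}\label{eq:ses}
0\to N(j)\longrightarrow N(j-1)\xrightarrow{\;\partial_j\;}N(j)\to0
\end{equation}
is exact. For $l>j$ it is, up to sign, a sequence of
$\partial_l$-complexes whose middle term is acyclic. The connecting map is
then an automorphism of the finite dimensional space $H(N(j);\partial_l)$.
It shifts the $\Z^m$-degree by the difference between the degrees of
$\partial_l$ and $\partial_j$, which is non-zero. So this space vanishes,
proving the claim.

If $x\in N$ is killed by every $\partial_j$, then~\eqref{eq:ses} shows
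successively that $x$ lies in $N(1),\ldots,N(m)$. For reasons of weight,
$N(m)\subseteq N_{c+m}$ and $N_{c+m}$ is killed by every $\partial_j$.
Writing $\Lambda=\Lambda(\partial_1,\ldots,\partial_m)$, we conclude that
\begin{equation}\label{eq:socle}
\operatorname{soc}_\Lambda N=N_{c+m}=\partial_m\cdots\partial_1N_c,
\qquad \dim N=2^m\dim N_{c+m}.
\end{equation}

Choose a subspace $N'\subseteq N_c$ which $\partial_m\cdots\partial_1$
maps isomorphically onto $N_{c+m}$. The map $\Lambda\otimes N'\to N$ is
injective on the socle, so it is injective, and by~\eqref{eq:socle} it is
bijective. Comparing the parts of weight $c$ gives $N'=N_c$. This
proves~(a).

\subsection*{Comparison of $R$ and $R^+$}
The weight $m+2$ part of $R\otimes U$ is $R_{m+1}\otimes u$. By the
branching rule, in $\Q\Sigma_{r+1}$ we have
\[
(1-z_{\lambda^+})z_\lambda=\sum_\kappa z_\kappa z_\lambda ,
\]
where $\kappa$ runs over the partitions obtained by adding a box to
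$\lambda$ outside its first row. All of these have $\kappa_1=m+1$. So
by~\eqref{eq:weights} the element $(1-z_{\lambda^+})z_\lambda$ of
$\Z_{(p)}\Sigma_{r+1}$ vanishes in weight $m+2$, first rationally and hence
also modulo~$p$. It follows that $R^+_{m+2}=R_{m+1}\otimes u$, and that
$\theta(x)=x\otimes u$ for $x\in R_{m+1}$.

Since $\partial_ju=0$, the map $\theta$ is $\Lambda$-linear. We have just
seen that it is bijective on socles, so it is injective, and
$\dim R=\dim R^+$ by~\eqref{eq:socle}. This proves~(b). \qed

\end{document}
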